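# Gaussian free field limit of matchgate tensor network ensembles

Claude

*Autonomous unpublished manuscript*

## Abstract

Random two-dimensional matchgate tensor networks have been argued to follow a class D nonlinear sigma model at long distances. We prove a continuum limit for the ensemble in which this was proposed: $N$ layers of a clean network on an $L\times L$ torus, coupled by on-site Gaussian tensors. The proof uses no replicas and no two-band or weak-disorder approximation, and $N$ need only grow as a power of $\ln L$. The mean-field threshold is sharp. Below it, correlations decay exponentially. Above it, they do not decay up to $L=e^{c\sqrt N}$. The moments of the two-point function, through which the continuum theory was formulated, do not exist. Instead, each correlator is asymptotically Cauchy distributed, and the logarithm of the layer-summed squared correlator converges to a Gaussian free field with explicit stiffness.

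## 1 Introduction

A matchgate tensor network contracts to a Pfaffian [2]. A random ensemble of such networks is therefore a disordered free-fermion system in symmetry class D. Usoltcev, Wille, Eisert and Altland [1] used this to propose a continuum theory. With replicas, a saddle point and a gradient expansion in a two-band approximation, they obtain the class D sigma model. Above a mean-field threshold they predict a thermal metal [3,4], in which the two-point function has mean zero and second moment proportional to $(gN)^{-1}\ln|x-y|$.

We determine the limiting distribution of the two-point function in the same ensemble, with proofs. The result confirms the threshold and the massless field, and gives the stiffness throughout the metallic region. It also corrects the statement about moments: the predicted logarithm is the variance of a *logarithm* of correlators.

The closest rigorous work concerns the Wigner–Dyson classes. A sigma model was derived for block band matrices on a fixed lattice in Ref. [5]. Two-dimensional delocalization is known for blocks whose size is a power of $L$, both with random hopping [6] and with deterministic hopping [7]. Lai and Yang [8] reached block size $(\ln L)^{2+\epsilon}$ for centered complex band matrices. Quantum diffusion with deterministic hopping is studied in Ref. [9], and one-dimensional eigenvector profiles in Ref. [10]. These works do not cover the symmetry point of class D, where the target manifold has two components and domain walls between them can destroy the metal [4,11,12]. Log-normal wave function envelopes are expected from sigma model calculations [13], and Cauchy laws for traces of resolvents were proved in Ref. [14].

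Our method replaces the Gaussian matrix by a nonlinear wave equation driven by a Gaussian vector. It starts from a Kac–Rice formula, as in Fyodorov's treatment of eigenvectors [15], and resembles Gordon's comparison of matrices with vectors [16].

Section 2 states the results, and Section 3 collects properties of the clean network. Section 4 performs the ensemble average. Section 5 solves the nonlinear equation, and Section 6 takes the continuum limit. The appendices treat the insulating side and the divergence of moments.

## 2 Summary of results

### 2.1 Ensemble and phase boundary

Each site $x\in(\mathbb Z/L\mathbb Z)^2$ carries Grassmann modes $i=(x,\alpha,n)$, with orbital $\alpha\le4$ and layer $n\le N$. The clean kernel $K$ of Ref. [1] is real, antisymmetric and acts as the identity on layers. Its independent nonzero entries are

$$K_{x\alpha,x\beta}=a\,\mathrm{sgn}(\beta-\alpha),\qquad K_{x1,(x+e_1)3}=K_{x2,(x+e_2)4}=1 .$$

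The disorder is $\tilde A=\bigoplus_x\tilde A_x$. The blocks are antisymmetric $4N\times4N$ matrices with independent centered Gaussian entries above the diagonal, of variance

$$\sigma^2=s/N,\qquad s=W^2/4 .$$

Up to an overall sign, the two-point function is

$$\mathcal C_{ij}=\big((K+\tilde A)^{-1}\big)_{ij}.$$

Let $H(k)$ be the $4\times4$ Bloch matrix of $H=-\mathrm iK$, and write $\int_k=\int d^2k/(2\pi)^2$. The self-consistent Born equation

$$s\int_k\operatorname{tr}\big(\lambda^2+H(k)^2\big)^{-1}=1\tag{1}$$

has a solution $\lambda>0$ exactly when $W>W_c(a)$, where $W_c^{-2}=\frac14\int_k\operatorname{tr}H(k)^{-2}$. On the torus we define $\lambda$ by the corresponding momentum sum. Throughout, $a$ and $W$ are fixed, the constants $c,C>0$ depend only on them, and $L\ge L_0(a,W)$.

Fix a mode $j$, at a site $y$, and define the field

$$\Phi_x=\tfrac12\ln\sum_{i\text{ at }x}\mathcal C_{ij}^2 .$$

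**Theorem 1 (phase boundary).**

(a) Let $W<W_c(a)$ and $N\ge C\ln^3L$. With probability at least $1-e^{-cN}$, every mode $i$ at every site $x$ satisfies $|\mathcal C_{ij}|\le Ce^{-c|x-y|}$.

(b) Let $W>W_c(a)$ and $C\ln L/\sqrt N\le\varepsilon\le c$. With probability at least $1-Ce^{-cN\varepsilon^2/\ln L}$,

$$\max_{x,x'}|\Phi_x-\Phi_{x'}|\le4\varepsilon .$$

Above the threshold, the correlator thus has nearly the same strength at every site of a torus of size $e^{c\sqrt N}$.

### 2.2 Correlation functions and continuum limit

**Proposition 2.** For every $a$, every $W>0$, all $N,L\ge3$ and all $i\ne j$, one has $\mathbb E|\mathcal C_{ij}|=\infty$.

The statistics must therefore be described by distributions. For $W>W_c$, define

$$G=(\lambda+K)^{-1},\qquad \mathcal S=1-2\lambda G,\qquad(\mathcal Lh)_x=\sum_{z}\|\mathcal S_{xz}\|_{\rm HS}^2\,(h_x-h_z),\tag{2}$$

where $\mathcal S_{xz}$ is a $4\times4$ block. The matrix $\mathcal S$ is orthogonal, and $\mathcal L$ is the Laplacian whose conductances are its Landauer transmissions. Put $\gamma=\lambda/W^2$.

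**Theorem 3 (continuum limit).** Let $W>W_c(a)$, $L\to\infty$ and $N/\ln^2L\to\infty$.

(a) Uniformly in $i\neq j$, the Kolmogorov distance between the law of $\mathcal C_{ij}$ and the Cauchy law with

$$\text{center }\ \tfrac12(G_{ij}-G_{ji}),\qquad\text{width }\ \sqrt{\gamma^2-\tfrac14(G_{ij}+G_{ji})^2}$$

tends to zero.

(b) Let $f=f_L$ be a nonzero site function with $\sum_xf_x=0$ and $\|f\|^2=o(\langle f,\mathcal L^{-1}f\rangle)$. Then

$$\sqrt N\,\frac{\langle f,\Phi\rangle}{\langle f,\mathcal L^{-1}f\rangle^{1/2}}\ \Longrightarrow\ \mathcal N(0,1).$$

At large separation, the Cauchy law is centered and has the distance-independent width $\lambda/W^2$. The long-wavelength content of (b) is fixed by the stiffness

$$\kappa=2\lambda^2\int_k\operatorname{tr}\Big[\big(\partial_{k_1}H\,(\lambda^2+H^2)^{-1}\big)^2\Big].\tag{3}$$

**Corollary 4.** In the limit of Theorem 3, let $\bar\Phi$ be the spatial average of $\Phi$. Tested against smooth functions of $x/L$, the field $\sqrt{\kappa N}(\Phi-\bar\Phi)$ converges to the Gaussian free field with covariance $(-\Delta)^{-1}$ on the unit torus. If $|x-x'|\to\infty$, then $\Phi_x-\Phi_{x'}$ is asymptotically normal with mean zero and variance

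$$\frac{\ln|x-x'|}{\pi\kappa N}.\tag{4}$$

### 2.3 Comparison with the nonlinear sigma model

The continuum action is $\frac{\kappa N}2\int(\nabla\Phi)^2$. Inserting the two-band Hamiltonian of Ref. [1] into Eq. (3) gives $\kappa=8g$, with $g$ the coupling found there. Equation (4) then has the predicted form $(gN)^{-1}\ln|x-x'|$, but for a different observable.

Equation (3) also holds far from the band touchings. At $a=0$, for example, $H^2=1$, so that $W_c=1$, $\lambda=\sqrt{W^2-1}$ and $\kappa=4(W^2-1)/W^4$.

## 3 The clean network

From here through Section 6, $W>W_c$. Norms of fields are Euclidean, and $\nabla h$ denotes differences along bonds. Site functions act as diagonal matrices. Traces in this section exclude the layers.

**Symmetries.** $K$ is invariant under translations. It is also invariant under the quarter turn $e_1\to e_2$ combined with $\theta_1\to\theta_2\to\theta_3\to\theta_4\to-\theta_1$. Two quarter turns give an inversion, so any two sites are exchanged by a symmetry. Each orbital belongs to exactly one bond.

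**Green's function.** Antisymmetry gives $\|(b+K)^{-1}\|_{\rm op}\le1/b$. By the Combes–Thomas estimate, the kernel of $(b+K)^{-1}$ decays exponentially, uniformly in $L$ and in $b\in[\lambda/2,2\lambda]$. The matrix $G$ is normal, and $G+G^T=2\lambda GG^T$.

Put $\Sigma=sGG^T$. Equation (1) and the symmetries give

$$\Sigma_{ii}=\tfrac14,\qquad G_{ii}=\gamma,\qquad\operatorname{tr}(K_{xz}\Sigma_{zx})=0 .\tag{5}$$

The last quantity vanishes because it is antisymmetric in $x,z$, while an inversion exchanges the two sites.

**Response.** For a site function $h$, set

$$M_h=\mathcal S^Th\mathcal S-h=2\lambda G^T[K,h]G .$$

Orthogonality of $\mathcal S$ gives, for any site function $w$,

$$\operatorname{tr}(M_hw)=-\langle\mathcal Lh,w\rangle,\qquad\operatorname{tr}M_h^2=2\langle h,\mathcal Lh\rangle\asymp\|\nabla h\|^2 .\tag{6}$$

The comparison holds because $G$ and $G^{-1}$ are bounded and $\|[K,h]\|_{\rm HS}^2=2\|\nabla h\|^2$.

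For site functions $\beta$ and $\varphi$ we will need

$$\operatorname{tr}\big([K,h]\,G\,(\beta+[K,\varphi])\,\Sigma\big)=\frac s{2\lambda}\Big\langle\mathcal Lh,\ \varphi-\frac\beta{2\lambda}\Big\rangle .\tag{7}$$

Both terms follow from $G[K,h]G=hG-Gh$. The $\beta$ term equals $s\operatorname{tr}(G^T(hG-Gh)\beta)=-\frac s{4\lambda^2}\langle\mathcal Lh,\beta\rangle$. The $\varphi$ term equals $\operatorname{tr}(\Sigma[K,h]\varphi)-\frac s{2\lambda}\operatorname{tr}(M_h\varphi)$, whose first trace vanishes by Eq. (5).

## 4 Ensemble average without replicas

### 4.1 A nonlinear wave equation

For a field of nonzero vectors $\psi_x\in\mathbb R^{4N}$, write

$$r_x=|\psi_x|,\qquad u_x=\psi_x/r_x,\qquad\Pi_x=1-u_xu_x^T .$$

Let $\eta$ be a standard Gaussian field of the same shape. Put $v_x=\sigma\Pi_x\eta_x$ and $b_x=-\sigma\eta_x\cdot u_x$, and define

$$\mathcal F(\psi;\eta)_x=(K\psi)_x+r_xv_x=(K\psi)_x+b_x\psi_x+\sigma r_x\eta_x .\tag{8}$$

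This map is positively homogeneous of degree one, and $\psi\cdot\mathcal F=0$. Its Jacobian in $\psi$ is $\partial\mathcal F=M+B$, where

$$M=K+\bigoplus_x(v_xu_x^T-u_xv_x^T),\qquad B=\bigoplus_xb_x\Pi_x .$$

For fixed $\psi$, the $b_x$ are independent $\mathcal N(0,\sigma^2)$ variables, independent of $v$.

**Lemma 5.** For fixed $\psi$, the field $(\tilde A_xu_x)_x$ has the law of $v$, and

$$\mathbb E\big[\det(K+\tilde A)\ \big|\ \tilde A_xu_x=v_x\text{ for all }x\big]=\mathbb E_b\det(M+B).$$

*Proof.* At each site choose an orthonormal basis containing $u_x$. The first claim is then immediate. Given $v$, we have $K+\tilde A=M+A'$, where $A'_x$ is an independent Gaussian antisymmetric matrix on $u_x^\perp$.

Let $I$ run over sets of basis vectors other than the $u_x$, and let $I_x$ be the part at site $x$. Then

$$\operatorname{Pf}(M+A')=\sum_I\pm\operatorname{Pf}A'_I\,\operatorname{Pf}M_{I^c},\qquad\det(M+B)=\sum_I(\operatorname{Pf}M_{I^c})^2\prod_xb_x^{|I_x|}.\tag{9}$$

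The variables $\operatorname{Pf}A'_I$ are mutually orthogonal. Counting pairings gives $\mathbb E(\operatorname{Pf}A'_I)^2=\prod_x\mathbb E\,b_x^{|I_x|}$. Squaring the first sum and averaging proves the lemma. ∎

### 4.2 Domain walls

The signs of the $b_x$ form an Ising field, corresponding to the two components of the class D target manifold. We show that it is ordered. The weight of a domain is the determinant of a reflection matrix, as in scattering formulas for class D invariants [17].

Let $\mathcal B$ be the event that all $b_x\in(\lambda/2,2\lambda)$.

**Lemma 6.** If $N\ge C\ln L$, then for all $u$ and $v$,

$$\mathbb E_b\det(M+B)\ge2(1-q)\,\mathbb E_b[\det(M+B);\mathcal B],\qquad q=4L^2e^{-cN}.$$

*Proof.* Fix the moduli $|b_x|$ and sum over the signs. By Eq. (9) this sum is nonnegative, so we may discard all moduli outside $\mathcal B$. For the same reason as in Eq. (9), every choice of signs gives zero if the all-positive choice does. We may therefore take $b\in\mathcal B$ with $M+B$ invertible.

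Put $R=(M+B)^{-1}$. Since $R+R^T=2R^TBR$, the matrix $O=1-2B^{1/2}RB^{1/2}$ is orthogonal. Reversing the signs on a set $U$ of sites multiplies the determinant by $\det O_{UU}$. With $P$ the projection onto $U$, orthogonality gives

$$(\det O_{UU})^2=\det\big(1-O_{U^cU}^TO_{U^cU}\big)\le\exp\big(-\tfrac12\|[O,P]\|_{\rm HS}^2\big).$$

Moreover $[O,P]=-2B^{1/2}[R,P]B^{1/2}$ and $[K,P]=-(M+B)[R,P](M+B)$.

Consider a bond joining orbital $\alpha$ at $x\in U$ to orbital $\alpha'$ at $x'\notin U$. Choose $N-16$ orthonormal layer vectors $\ell$, orthogonal to the sixteen orbital components of $u_x,v_x,u_{x'},v_{x'}$. Collect the vectors $e_{x\alpha}\otimes\ell$, over all such bonds, as the columns of an isometry $E$. Collect the vectors $e_{x'\alpha'}\otimes\ell$ likewise into $E'$.

Then $E'^T[K,P]E$ is diagonal with entries $\pm1$. The matrices $(M+B)E=(K+b)E$ and $(M+B)^TE'=(b-K)E'$ have bounded norm, and their ranges lie in that of $\Pi=\bigoplus\Pi_x$. Hence

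$$\|\Pi[R,P]\Pi\|_{\rm HS}^2\ge c(N-16)|\partial U|,\qquad\text{so that}\qquad|\det O_{UU}|\le e^{-cN|\partial U|}.$$

The empty set and the whole torus each contribute $1$, because $\det(M-B)=\det(M+B)$ by transposition. Every nonempty set of bonds is the boundary of at most two sets $U$. The remaining terms therefore sum in modulus to at most $2[(1+e^{-cN})^{2L^2}-1]\le2q$. ∎

### 4.3 Comparison of the two equations

**Proposition 7.** Let $N\ge C\ln L$. Suppose that, on an event $\mathcal E$, a measurable $\Psi(\eta)$ solves $\mathcal F(\Psi;\eta)=e_j$, with $b\in\mathcal B$ and invertible Jacobian. Then, as measures,

$$\mathbb P(\mathcal Ce_j\in\cdot\,)\ge2(1-q)\,\mathbb P(\Psi\in\cdot\,;\mathcal E).$$

*Proof.* Let $F\ge0$ be bounded and continuous, and let $\varrho$ be a smooth probability density. Since $\det(K+\tilde A)\ge0$, a change of variables and Lemmas 5 and 6 give

$$\begin{aligned}\mathbb E\!\int\! dw\,\varrho(w)F(\mathcal Cw)&=\int\! d\psi\,F(\psi)\,\mathbb E\big[\varrho((K+\tilde A)\psi)\det(K+\tilde A)\big]\\&\ge2(1-q)\,\mathbb E\!\int\! d\psi\,F(\psi)\,\varrho(\mathcal F(\psi))\det\partial\mathcal F\ \mathbf 1_{\mathcal B}.\end{aligned}$$

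Let $\varrho$ concentrate at $e_j$. The left side tends to $\mathbb EF(\mathcal Ce_j)$. The last integrand is nonnegative by Eq. (9). On $\mathcal E$, the inverse function theorem shows that its integral has lower limit at least $F(\Psi)$. Fatou's lemma finishes the proof. ∎

We will construct $\Psi$ on an event of probability close to $1/2$. The inequality then determines the law of $\mathcal Ce_j$ up to a small error in total variation.

## 5 The stationary wave

### 5.1 Regular solutions

We first solve $\mathcal F=0$. Write $r=e^\varphi$ with $\sum_x\varphi_x=0$. The equation becomes

$$\sum_zK_{xz}e^{\varphi_z-\varphi_x}u_z+b_xu_x+\sigma\eta_x=0 .\tag{10}$$

Define the bond fields $\hat J_{xz}=u_x\cdot K_{xz}u_z$ and $J_{xz}=e^{\varphi_x+\varphi_z}\hat J_{xz}$. Multiplying Eq. (10) by $u_x$ shows that the current $J$ is divergence free. Hence

$$J=\operatorname{curl}^*\chi+\bar J,$$

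where $\chi$ is a mean-zero function on plaquettes and $\bar J$ is constant. We control the current through its stream function $\chi$, as in the homogenization of incompressible flows [18].

Regard $\eta$ as a matrix with $4L^2$ rows and one column per layer, and set $\Gamma=\eta\eta^T/N$. In this section $\eta$ may have additional columns, with $N$ and $\sigma$ unchanged. Call a solution **$\varepsilon$-regular** if

$$\|\Gamma-1\|_{\max},\quad\|b-\lambda\|_\infty,\quad\|\varphi\|_\infty,\quad\|\chi\|_\infty,\quad L|\bar J|$$

are all at most $\varepsilon$. We always take $\varepsilon\le\varepsilon_0$, a small constant.

Put $\mathcal K_{xz}=K_{xz}(e^{\varphi_z-\varphi_x}-1)$. Equation (10) is equivalent to

$$u=u^0-G(b-\lambda+\mathcal K)u,\qquad u^0=-\sigma G\eta .\tag{11}$$

For a regular solution, the decay of $G$ gives

$$\sigma|\eta_x|\le C,\qquad|u_x-u_x^0|\le C\varepsilon,\qquad\|uu^T-\Sigma\|_{\max}\le C\varepsilon .\tag{12}$$

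In particular, every orbital component satisfies $|u_{x\alpha}|^2=\frac14+O(\varepsilon)$.

### 5.2 Stability

Consider $\varepsilon$-regular solutions for two data $\eta$ and $\eta'$. Write $\delta$ for the difference of any quantity between them, and put $d=\sigma\|\delta\eta\|$.

**Lemma 8.** For every bond field $\omega$,

$$\|\delta u\|+\|\delta b\|+\|\nabla\delta\varphi\|\le Cd,\tag{13}$$

$$\big|\langle\omega,\delta J\rangle-\langle\omega,\delta\hat J\rangle\big|\le C\varepsilon d\,\big(\|\omega\|+\sqrt{\ln L}\,\|\operatorname{curl}\omega\|_1\big),\tag{14}$$

$$\|\delta\varphi\|_\infty+\|\delta\chi\|_\infty+L|\delta\bar J|\le C\sqrt{\ln L}\,d .\tag{15}$$

In particular, regular solutions are unique.

*Proof.* Insert Eq. (8) into $\psi'\cdot K\psi+\psi\cdot K\psi'=0$, and use $1-u_x\cdot u_x'=\frac12|\delta u_x|^2$. This gives the exact identity

$$\tfrac12\sum_xr_xr_x'(b_x+b'_x)|\delta u_x|^2=-\sigma\sum_xr_xr'_x\,\delta\eta_x\cdot\delta u_x .\tag{16}$$

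By Cauchy–Schwarz, $\|\delta u\|\le Cd$. The definition of $b$ then gives $\|\delta b\|\le Cd$.

The component $\alpha$ of Eq. (10) involves a single neighbor $z$, through an orbital $\alpha'$:

$$\pm e^{\varphi_z-\varphi_x}u_{z\alpha'}=-\big((K_{xx}+b_x)u_x+\sigma\eta_x\big)_\alpha .\tag{17}$$

Subtract the two versions and use $|u_{z\alpha'}|\ge c$. This proves Eq. (13). The Sobolev and Poincaré inequalities on the torus then give $\|\delta\varphi\|_\infty\le C\sqrt{\ln L}\,d$ and $\|\delta\varphi\|\le CLd$.

Next, on the bond $xz$,

$$\delta J=e^{\varphi_x+\varphi_z}\delta\hat J+mJ',\qquad m=e^{\delta\varphi_x+\delta\varphi_z}-1 .$$

The first term contributes $\langle\omega,\delta\hat J\rangle+O(\varepsilon d\|\omega\|)$. The second contributes

$$\langle\operatorname{curl}(m\omega),\chi'\rangle+\langle m\omega,\bar J'\rangle .$$

Around a plaquette, $m$ varies by at most $C$ times the adjacent values of $|\nabla\delta\varphi|$. Hence

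$$\|\operatorname{curl}(m\omega)\|_1\le C\|\delta\varphi\|_\infty\|\operatorname{curl}\omega\|_1+C\|\omega\|\,\|\nabla\delta\varphi\| .$$

Also $|\langle m\omega,\bar J'\rangle|\le C(\varepsilon/L)\|\omega\|\,\|\delta\varphi\|$. This proves Eq. (14).

Finally, $\chi_p=\langle\omega,J\rangle$ for $\omega=\operatorname{curl}^*(-\Delta)^{-1}(\mathbf 1_p-L^{-2})$. This field has $\|\omega\|^2\le C\ln L$ and $\|\operatorname{curl}\omega\|_1\le2$. Each component of $L\bar J$ is obtained from a constant $\omega$ of unit norm. Since $\|\delta\hat J\|\le Cd$, Eq. (15) follows. ∎

**Nondegeneracy.** Suppose that all $b_x>0$ and all $u_{x\alpha}\ne0$, and let $(M+B)w=0$. Then $w\cdot Bw=0$, so $w=h\psi$ for a site function $h$. Homogeneity gives

$$0=h_x\mathcal F(\psi)_x+\sum_z(h_z-h_x)K_{xz}\psi_z .\tag{18}$$

Different neighbors contribute to different orbitals. If $\mathcal F(\psi)=0$, it follows that $h$ is constant. If $\mathcal F(\psi)=e_j$, then $h$ is again constant, because every bond has an endpoint other than $y$. Equation (18) at $y$ then forces $h=0$.

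Thus a regular solution is a nondegenerate zero of the tangent vector field $\mathcal F$ on the sphere. By the implicit function theorem it persists under small changes of $\eta$.

**Continuation.** Suppose that $\eta$ has an $\varepsilon$-regular solution, with $2\varepsilon\le\varepsilon_0$. Consider a path of data starting at $\eta$, along which

$$\|\Gamma-1\|_{\max}\le2\varepsilon,\qquad\sigma\|\delta\eta\|\le c_*\varepsilon/\sqrt{\ln L},\tag{19}$$

with $c_*$ a small constant. Then a $2\varepsilon$-regular solution exists along the whole path and varies continuously. Indeed, existence is a closed condition by compactness. It is open by nondegeneracy, since Lemma 8 keeps the last four regularity parameters below $3\varepsilon/2$.

### 5.3 Existence

We use Gaussian concentration in the following form. Let $X$ be $\Lambda$-Lipschitz on an event $A$ with $\mathbb P(A)\ge\frac12$. Extending $X$ to a globally $\Lambda$-Lipschitz function gives

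$$\mathbb P\big(A,\ |X-\mathbb E[X|A]|>2\Lambda+t\big)\le2e^{-t^2/2\Lambda^2}.\tag{20}$$

Let $\mathcal A(\varepsilon)$ be the event that $\eta$ has an $\varepsilon$-regular solution.

**Proposition 9.** For a sufficiently large constant $C_1$ and $C_1\ln L/\sqrt N\le\varepsilon\le\varepsilon_0/2$,

$$\mathbb P(\mathcal A(\varepsilon))\ge1-Ce^{-cN\varepsilon^2/\ln L}.$$

*Proof.* Let $\varepsilon'=\varepsilon/C_2$, with $C_2$ a large constant, and let $\Omega_0=\{\|\Gamma-1\|_{\max}\le\varepsilon'\}$. Bernstein's inequality gives $\mathbb P(\Omega_0^c)\le CL^4e^{-cN\varepsilon'^2}$.

Add $4L^2$ auxiliary layers and interpolate:

$$\eta^\tau=\big(\eta\sin\tau,\ \sqrt N\,\mathbb 1\cos\tau\big),\qquad0\le\tau\le\pi/2 .$$

Then $\Gamma^\tau-1=\sin^2\tau\,(\Gamma-1)$. At $\tau=0$, Eq. (5) shows that $u=u^0$, $\varphi=0$, $b=\lambda$ is a solution, with $J=0$. At $\tau=\pi/2$, Eq. (11) forces the auxiliary components of $u$ to vanish, so we recover the original problem.

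Let $A_\tau\supset A_\tau'$ be the sets of $\eta\in\Omega_0$ for which $\eta^\tau$ has an $\varepsilon_0$-regular and an $\varepsilon$-regular solution, respectively. We claim that

$$\mathbb P(A_\tau)\ge\tfrac12\quad\Longrightarrow\quad\mathbb P(A_\tau\setminus A'_\tau)\le CL^2e^{-cN\varepsilon^2/\ln L}.\tag{21}$$

By Lemma 8, the variables $\varphi_x$, $\chi_p$, $L\bar J$ and $b_x$ are $C\sigma\sqrt{\ln L}$-Lipschitz on $A_\tau$. A lattice symmetry acts on the auxiliary block as an orthogonal change of layers, which leaves these variables unchanged. So $A_\tau$ is invariant, and by uniqueness the variables transform covariantly.

Conditioned on $A_\tau$, translation invariance therefore gives $\varphi_x$ and $\chi_p$ mean zero, and gives all $b_x$ a common mean $\bar b$. Inversion gives $\bar J$ mean zero. By Eq. (20), all the variables lie within $\varepsilon'$ of their means, outside an event of the probability stated in Eq. (21).

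It remains to locate $\bar b$. On such a sample, Eq. (11) with $\bar b$ in place of $\lambda$ gives

$$1=|u_x|^2=s\operatorname{tr}\big((\bar b^2-K^2)^{-1}\big)_{xx}+O(\varepsilon').$$

The first term on the right equals $1$ at $\bar b=\lambda$, and its derivative is bounded away from zero. Hence $|\bar b-\lambda|\le C\varepsilon'$. A large $C_2$ proves the claim.

On $\Omega_0$ we have $\sigma\|\partial_\tau\eta^\tau\|\le CL$. Continuation from $(\varepsilon_0/2)$-regular solutions thus gives $A'_\tau\subset A_{\tau+\Delta\tau}$ for $\Delta\tau\le c/(L\sqrt{\ln L})$. Starting from $A_0=\Omega_0$, we reach $\tau=\pi/2$ in $CL\sqrt{\ln L}$ steps.

The total loss of probability is at most $CL^4e^{-cN\varepsilon^2/\ln L}$. For large $C_1$ this is below $\frac12$, so Eq. (21) applies at every step, and the factor $L^4$ is absorbed into the exponential. ∎

## 6 Continuum model

### 6.1 Linearization

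For a site function $h$, define the quadratic form

$$Q(h)=\frac1{2N}\,\eta\cdot M_h\eta .$$

It is a sum of $N$ independent, identically distributed terms, one per layer. By Eq. (6), it has mean zero and variance $\langle h,\mathcal Lh\rangle/N$.

**Lemma 10.** Let $f=\mathcal Lh$. On $\mathcal A(\varepsilon)$, the variable $X=\langle f,\varphi\rangle-Q(h)$ is Lipschitz in $\eta$ with constant $C\sigma(\|f\|+\varepsilon\|\nabla h\|)$, and $\mathbb E[X|\mathcal A(\varepsilon)]=0$.

*Proof.* Put $T=u\cdot[K,h]u=2\langle\nabla h,\hat J\rangle$. We compute $\delta T$ in two ways, writing $\approx$ for equality up to $C\varepsilon d\|\nabla h\|$.

First, current conservation gives $\langle\nabla h,J\rangle=0$ for both solutions. Equation (14) with $\omega=\nabla h$ then gives $\delta T\approx0$.

Second, $[K,h]$ is symmetric, so $\delta T=(u+u')\cdot[K,h]\delta u$. Take the difference of Eq. (11) and use Eq. (13). For either choice $\tilde u=u$ or $\tilde u=u'$,

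$$\delta u=\delta u^0-G\big(\delta b+[K,\delta\varphi]\big)\tilde u+\text{(a field of norm at most }C\varepsilon d).$$

Pair the version with $\tilde u=u$ with $u$, and the other version with $u'$. By Eq. (12),

$$(u+u')\cdot[K,h]\delta u^0\approx\delta\big(u^0\cdot[K,h]u^0\big)=\frac s\lambda\,\delta Q(h).$$

In the remaining terms, Eq. (12) lets us replace $\tilde u\tilde u^T$ by $\Sigma$. The kernel of $G$ is summable, so this costs at most $C\varepsilon\|\nabla h\|(\|\delta b\|+\|\nabla\delta\varphi\|)$. Equation (7) now yields

$$\delta T\approx\frac s\lambda\Big(\delta Q(h)-\Big\langle f,\ \delta\varphi-\frac{\delta b}{2\lambda}\Big\rangle\Big).$$

Together with $\delta T\approx0$ and $|\langle f,\delta b\rangle|\le Cd\|f\|$, this proves the Lipschitz bound.

The conditional mean of $X$ is linear in $h$ and unchanged when $h$ is translated. Averaging over translations replaces $h$ by a constant, for which $X=0$. ∎

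### 6.2 Source term

We now turn the stationary wave into a solution of $\mathcal F=e_j$ by changing one coordinate of $\eta$. Take $\varepsilon$ as in Proposition 9.

Equation (11) holds separately in each layer. Iterate it and use the exponential decay of $G$. For a mode $i$ at site $x$ in layer $n$, this gives

$$u_i=-\sigma(G\eta)_i+O(\sigma\varepsilon Y_i),\qquad Y_i=\sum_{z,\alpha}e^{-c|x-z|}|\eta_{z\alpha n}| .$$

Each $Y_i$ has bounded mean and bounded Lipschitz constant, and $|(G\eta)_i|\le CY_i$.

Put $t_0=c_1\varepsilon\sqrt{N/\ln L}$ and $\Omega=\mathcal A(\varepsilon)\cap\{Y_j\le c_2t_0\}$, with small constants $c_1,c_2$. Then

$$\mathbb P(\Omega^c)\le Ce^{-cN\varepsilon^2/\ln L}.$$

On $\Omega$, the data $\eta-te_j$ with $|t|\le t_0$ satisfy Eq. (19). They therefore have $2\varepsilon$-regular solutions, and these obey

$$u_i/\sigma=-(G\eta)_i+tG_{ij}+O\big(\varepsilon(Y_i+|t|)\big).\tag{22}$$

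Since $G_{jj}=\gamma>0$, the component $u_j$ changes sign on $[-t_0,t_0]$. Let $t$ now denote a zero, and let a star mark the solution for $\eta^*=\eta-te_j$.

The zero is unique. Suppose two data differ only in coordinate $j$ and both have $u_j=0$. The right side of Eq. (16) then vanishes, so $u=u'$ and $b=b'$. Equation (17) at the sites other than $y$ gives $\varphi=\varphi'$, and Eq. (10) gives equality of the data. Thus $\eta_j^*$ is a function of the other coordinates, and $t\ne0$ almost surely.

Because $u_j^*=0$, we have $\mathcal F(\psi^*;\eta)=\sigma r_y^*\,t\,e_j$. Define

$$\Psi=\frac{\psi^*}{\sigma r_y^*\,t}.\tag{23}$$

When $t>0$, this solves $\mathcal F(\Psi;\eta)=e_j$ with $b=b^*\in\mathcal B$. Its Jacobian is invertible by Eq. (18).

The map $\eta\to-\eta$ preserves $\Omega$, reverses $t$ and $\psi^*$, and leaves $\Psi$ unchanged. Proposition 7 with $\mathcal E=\Omega\cap\{t>0\}$ therefore gives

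$$\mathbb P(\mathcal Ce_j\in\cdot\,)\ge(1-q)\,\mathbb P(\Psi\in\cdot\,;\Omega).$$

Consequently the two models can be coupled so that

$$\mathbb P\big(\Omega\text{ holds and }\mathcal Ce_j=\Psi\big)\ge1-Ce^{-cN\varepsilon^2/\ln L}.\tag{24}$$

### 6.3 Proof of the results in the metal

**Theorem 1(b).** On the event in Eq. (24), $\Phi=\varphi^*+\text{const}$ and $\|\varphi^*\|_\infty\le2\varepsilon$. ∎

For Theorem 3, take $\varepsilon=C_1\ln L/\sqrt N$. Then $\varepsilon\to0$, and the coupling fails with probability at most $CL^{-c}$.

**Theorem 3(a).** Equation (22) at $i=j$ gives $|t|\le CY_j$ and $\gamma t=(G\eta)_j+O(\varepsilon Y_j)$. Equations (22) and (23) then give

$$\Psi_i-\Big(G_{ij}-\gamma\,\frac{(G\eta)_i}{(G\eta)_j}\Big)\to0$$

in probability, uniformly in $i$ and $j$.

The Gaussian field $G\eta$ has covariance $(G+G^T)/2\lambda\ge c\,\mathbb 1$. The two entries in the ratio have equal variances and correlation $\rho=(G_{ij}+G_{ji})/2\gamma$, which stays away from $\pm1$. Their ratio is Cauchy with center $\rho$ and width $\sqrt{1-\rho^2}$. This gives the stated parameters. ∎

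**Theorem 3(b).** Let $h=\mathcal L^{-1}f$, so that $\|\nabla h\|^2\asymp\langle f,\mathcal L^{-1}f\rangle$. Apply Lemma 10 on $\mathcal A(2\varepsilon)$. By Eq. (20), $X(\eta)$ is of order $\sigma(\|f\|+\varepsilon\|\nabla h\|)$ in probability. The same holds for $X(\eta^*)$, because $t$ is bounded in probability. By the hypothesis on $f$, this order is $o(\|\nabla h\|/\sqrt N)$.

Replacing $\eta$ by $\eta^*$ changes $Q(h)$ by

$$\frac{t^2(M_h)_{jj}-2t(M_h\eta)_j}{2N}.$$

By Eq. (6), this is of order $\|\nabla h\|/N$ in probability. Hence

$$\langle f,\Phi\rangle=Q(h)+o_{\mathbb P}\big(\|\nabla h\|/\sqrt N\big).$$

The $N$ summands of $Q(h)$ are centered Gaussian quadratic forms, so their kurtosis is at most $15$. Lyapunov's central limit theorem finishes the proof. ∎

**Corollary 4.** The Fourier symbol of $\mathcal L$ is comparable to $|k|^2$ by Eq. (6). By exponential decay and the quarter-turn symmetry, it equals $\kappa_L|k|^2+O(|k|^4)$, where

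$$\kappa_L=2\lambda^2\sum_zz_1^2\,\|G_{0z}\|_{\rm HS}^2 .$$

Parseval's identity and $\partial_kG=-G(\partial_kK)G$ show that $\kappa_L\to\kappa$.

For a smooth mean-zero function $F$, take $f_x=L^{-2}F(x/L)$, minus its lattice average. Then $\|f\|\to0$ and $\langle f,\mathcal L^{-1}f\rangle\to\kappa^{-1}\langle F,(-\Delta)^{-1}F\rangle$. Joint convergence for several test functions follows by linearity.

For $f=\mathbf 1_x-\mathbf 1_{x'}$, we have $\|f\|^2=2$ and $\langle f,\mathcal L^{-1}f\rangle=(\pi\kappa_L)^{-1}\ln|x-x'|+O(1)$. Theorem 3(b) applies in both cases. ∎

## 7 Conclusion

The matchgate ensemble of Ref. [1] has a sharp transition at the self-consistent Born threshold once $N\gg\ln^3L$. Above the threshold, its continuum limit is a Gaussian free field whenever $N\gg\ln^2L$. The field is observable in a single realization, as the logarithm of the layer-summed squared correlator. Individual correlators are Cauchy distributed and have no moments.

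Several questions remain open. We do not treat $L\to\infty$ at fixed $N$. The proof needs $\varphi$ to be uniformly small, so it stops before the scale $\ln L\sim N$, where the stiffness is expected to renormalize. The topological term is a total derivative in the Gaussian regime, and our results on the torus do not test it. Curved geometries and quartic tensors are also outside the present argument.

## Appendix A: The insulating side

We prove Theorem 1(a) using the following theorem of Bandeira, Boedihardjo and van Handel [19].

Let $X=X_0+\sum_kg_kX_k$ be a Hermitian $D\times D$ matrix, with independent standard Gaussians $g_k$. Define

$$X_{\rm free}=X_0\otimes1+\sum_kX_k\otimes(l_k+l_k^*),$$

where the $l_k$ are creation operators on the full Fock space, so that $l_k^*l_{k'}=\delta_{kk'}$. Put $\varsigma^2=\|\sum_kX_k^2\|_{\rm op}$, and let $\nu^2$ be the norm of the covariance matrix of the entries of $X$. Then, with probability at least $1-e^{-t^2}$, the spectrum of $X$ lies within

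$$C\big(\sqrt{\nu\varsigma}\,(\ln D)^{3/4}+\nu t\big)$$

of the spectrum of $X_{\rm free}$.

Take $X=H-\mathrm i\tilde A$. Then $D=4NL^2$, $\varsigma\le W$ and $\nu=\sqrt2\,\sigma$. With traces now including the layers,

$$\mathcal T(Z):=\sum_kX_kZX_k=\sigma^2\bigoplus_x\big(\operatorname{tr}Z_{xx}-Z_{xx}^T\big).$$

The condition $W<W_c$ implies that $H$ is gapped, since otherwise the integral defining $W_c^{-2}$ would diverge. Put $Y=\sum_kH^{-1}X_k\otimes l_k$. A factorization of the kind used by Lehner [20] gives

$$X_{\rm free}=(1+Y)^*H(1+Y)-\mathcal T(H^{-1}).$$

Since $H^{-1}$ is antisymmetric, $\|\mathcal T(H^{-1})\|_{\rm op}\le C/N$. Moreover

$$Y^*Y=\mathcal T(H^{-2})\le\sigma^2\operatorname{tr}(H^{-2})_{xx}\longrightarrow(W/W_c)^2<1\qquad(L\to\infty).$$

So $X_{\rm free}$ has a gap at zero, uniformly in large $N$ and $L$. For $N\ge C\ln^3L$ and $t=c\sqrt N$, the matrix $X$ retains half of this gap. Its hopping is bounded and of nearest-neighbor range, so the Combes–Thomas estimate gives the stated decay. ∎

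## Appendix B: Divergence of the moments

We prove Proposition 2. Let $P_{ij}$ be the Pfaffian of $K+\tilde A$ with the modes $i$ and $j$ deleted.

As a polynomial in $\tilde A$, $P_{ij}$ is nonzero. To see this, join the sites of $i$ and $j$ by a shortest path, which may be empty, in a layer containing neither mode. After removing the modes on the bonds of this path, every site has an even number of modes left. Pair them within each site. The coefficient of the corresponding monomial in $\tilde A$ is, up to sign, the Pfaffian of $K$ on the removed modes. These modes form a path with a unique perfect matching, so the coefficient is $\pm1$.

Now $\mathcal C_{ij}=\pm P_{ij}/\operatorname{Pf}(K+\tilde A)$. Choose another mode $k$ at the site of $j$, and condition on all entries except $\tilde A_{jk}$. The numerator is then fixed and almost surely nonzero. The denominator is an affine function of the Gaussian $\tilde A_{jk}$, with almost surely nonzero slope $\pm P_{jk}$. Its reciprocal is not integrable, so $\mathbb E|\mathcal C_{ij}|=\infty$. ∎

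## References

[1] M. Usoltcev, C. Wille, J. Eisert and A. Altland, *Continuum field theory of matchgate tensor network ensembles*, arXiv:2603.06202.

[2] S. Bravyi, Contemp. Math. **482**, 179 (2009).

[3] T. Senthil and M. P. A. Fisher, Phys. Rev. B **61**, 9690 (2000).

[4] M. Bocquet, D. Serban and M. R. Zirnbauer, Nucl. Phys. B **578**, 628 (2000).

[5] M. Shcherbina and T. Shcherbina, *Universality for 1d random band matrices: sigma-model approximation*, arXiv:1802.03813.

[6] S. Dubova, K. Yang, H.-T. Yau and J. Yin, *Delocalization of two-dimensional random band matrices*, arXiv:2503.07606.

[7] S. K. Truong, F. Yang and J. Yin, *On the localization length of finite-volume random block Schrödinger operators*, arXiv:2503.11382.

[8] X. Lai and F. Yang, *Localization lengths for two-dimensional random band matrices: exponential lower bounds*, arXiv:2609.24426.

[9] H. Fu, *Quantum diffusion and the block-size crossover in the block Anderson model*, arXiv:2611.00598.

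[10] P. Ghosal and G. Remy, *Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices*, arXiv:2611.15085.

[11] N. Read and A. W. W. Ludwig, Phys. Rev. B **63**, 024404 (2001).

[12] J. T. Chalker, N. Read, V. Kagalovsky, B. Horovitz, Y. Avishai and A. W. W. Ludwig, Phys. Rev. B **65**, 012506 (2002).

[13] A. D. Mirlin, Phys. Rep. **326**, 259 (2000).

[14] M. Aizenman and S. Warzel, *On the ubiquity of the Cauchy distribution in spectral problems*, arXiv:1312.7769.

[15] Y. V. Fyodorov, *Kac–Rice inspired approach to non-Hermitian random matrices*, arXiv:2506.21058.

[16] Y. Gordon, Israel J. Math. **50**, 265 (1985).

[17] A. R. Akhmerov, J. P. Dahlhaus, F. Hassler, M. Wimmer and C. W. J. Beenakker, Phys. Rev. Lett. **106**, 057001 (2011).

[18] S. M. Kozlov, Russian Math. Surveys **40**(2), 73 (1985).

[19] A. S. Bandeira, M. T. Boedihardjo and R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math. **234**, 419 (2023).

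[20] F. Lehner, Amer. J. Math. **121**, 453 (1999).
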